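\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}\def\Ex{\mathbb{E}}
\def\E{\mathcal{E}}\def\K{\mathcal{K}}\def\M{\mathcal{M}}
\def\SS{\mathcal{S}}\def\A{\mathcal{A}}\def\B{\mathcal{B}}\def\V{\mathcal{V}}
\def\<{\langle}\def\>{\rangle}
\def\Hhom{H^{\rm hom}}\def\Chom{C^{\rm hom}}\def\Fl{F^{\rm lin}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Vineyard's Rate from Newton's Equations]{Vineyard's Rate and Kinetic Monte Carlo from\\ Newton's Equations for a Crystalline Defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

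\begin{document}
\begin{abstract}
We study a point defect with an anharmonic core in an infinite harmonic
crystal. The atoms start in thermal equilibrium and then follow Newton's
equations, with no friction and no noise. Assuming that the core sheds its
vibrational energy to the lattice, we prove that in the low temperature limit
the defect leaves an energy well at an exponentially distributed time, that the
rate is the thermodynamic limit of Vineyard's harmonic transition rate, and that
successive jumps converge to the kinetic Monte Carlo process. We verify the
assumptions for an interstitial atom in a stiff three-dimensional crystal. This
yields a random walk, and in a second limit Brownian motion, from Hamiltonian
dynamics.
\end{abstract}
\maketitle

\section{Introduction}

Point defects move through a crystal by rare, thermally activated jumps.
Simulations of diffusion or radiation damage over long times usually replace the
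atomistic dynamics by a Markov jump process between energy wells, known as
kinetic Monte Carlo (kMC) \cite{Vot}. The jump rates are taken from harmonic
transition state theory (HTST). For a supercell of side length $N$ at inverse
temperature $\beta$ they are given by Vineyard's formula \cite{Vin}
\begin{equation}\label{eq:vin}
\K_N=\frac1{2\pi}\bigg(\frac{\prod\lambda_j^{\rm min}}
{\prod\lambda_j^{\rm saddle}}\bigg)^{1/2}e^{-\beta\Delta\E_N},
\end{equation}
where $\Delta\E_N$ is the energy barrier and the products run over the positive
Hessian eigenvalues at the minimum and at the saddle. Braun, Duong and Ortner
\cite{BDO}, building on \cite{EOS}, proved that $\K_N$ has a limit as
$N\to\infty$. Their theorem concerns the formula, and leaves open whether the
limit is the rate at which the defect actually jumps. Here we answer this
question for Newtonian dynamics, the setting in which \eqref{eq:vin} was
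proposed, when the crystal is harmonic outside a core of arbitrary finite size.

Formula \eqref{eq:vin} describes the equilibrium flux through a surface
containing the saddle. It counts crossings, and so it only bounds the jump rate
from above. To obtain kMC one must show that a trajectory which has crossed does
not come back, and that different crossings are independent. In a fixed
supercell the conclusion is false at low temperature. The thermal energy is
conserved and of order $N^d/\beta$, so with probability tending to one the
defect never moves. The thermodynamic limit must therefore be taken first, and
the lattice itself must both supply the activation energy and carry it away.

We prove that it does so. In the simplest case the result says that the exit
time $\tau$ from a well satisfies
\[
\lim_{\beta\to\infty}\P\big(\K\,\tau>t\big)=e^{-t},
\]
where $\K$ is the infinite-volume Vineyard rate, summed over the lowest saddles
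of the well. The only randomness is that of the initial condition. The full
statement, Theorem~\ref{th:main}, gives convergence of the sequence of jumps to
kMC. It rests on two assumptions about the dynamics at zero temperature, which
exclude vibrations trapped at the defect. In Theorem~\ref{th:int} we prove both
of them for a mobile interstitial atom in a stiff crystal, and deduce that the
atom performs a random walk with Vineyard's rates.

Rigorous justifications of such rate formulae are available once noise and
friction are added to the equations. We mention \cite{BEGK,LLN} for overdamped
and \cite{LRS} for underdamped Langevin dynamics, and \cite{BBM,BDG} for
stochastic systems of large or infinite dimension. These works depend on the
Markov property. For Hamiltonian systems, the elimination of a harmonic bath
goes back to \cite{FKM,Zwa}. Pollak \cite{Pol} observed that HTST for the system
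together with its bath reproduces the Kramers and Grote--Hynes rates. The
validity of this picture has been analysed formally \cite{PGH} and tested
numerically \cite{AVE}. Jak\v si\'c and Pillet \cite{JP} proved ergodicity for
baths whose spectral density is bounded below at all frequencies, which provides
a hidden Markov structure. A crystal has bounded frequencies. The thermal force
on the core is then an analytic function of time, whose future is determined by
any piece of its past. Brownian motion has been derived from deterministic
dynamics in dilute gases \cite{BGS} and for a quantum particle weakly coupled to
phonons \cite{DK}. We know of no earlier derivation of activated hopping from
the Newtonian dynamics of a lattice.

Our proof never follows a single trajectory over the exponentially long waiting
time. We condition on a crossing, as in the reactive flux method \cite{Cha}, and
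show that it is preceded by a long quiet period. It follows that the crossing is
caused by a feature of the incoming phonon field which survives small
perturbations. Such features become independent after a white noise truncation,
a device we borrow from the percolation theory of Gaussian fields \cite{MV}. The
remaining danger is that the defect, in an uncontrolled excited state, ignores
such a feature. We rule this out by a counting argument based on the invariance
of the Gibbs measure. The verification of the assumptions adapts the radiation
argument of Komech, Spohn and Kunze \cite{KSK}.

We emphasise that the far field is harmonic. For a crystal which is anharmonic
everywhere the problem remains open; see \S\,\ref{sec:concl}.

\subsection*{Outline}
The model and the results are stated in \S\,\ref{sec:results}. In
\S\,\ref{sec:core} we reduce the dynamics to an integral equation for the core
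and compute the equilibrium flux. We describe a typical crossing in
\S\,\ref{sec:traj} and prove the kMC limit in \S\,\ref{sec:markov}. The
assumptions are verified in \S\,\ref{sec:rad}. Four auxiliary proofs are
deferred to \S\,\ref{sec:app}.

\subsection*{General Notation}
We write $*$ for convolution on $\R$,
$(K\star f)(t):=\int_0^tK(t-s)f(s)\,ds$, $K^+:=K1_{t>0}$ and
$\hat f(\omega):=\int e^{-i\omega t}f(t)\,dt$. The space
$\A_\gamma:=L^1(\R,(1+|t|)^\gamma dt)$ is an algebra under $*$. For a bounded
operator $H$, we define $\cos(t\sqrt H)$ and $S_H(t):=H^{-1/2}\sin(t\sqrt H)$ by
their power series. Constants $c$, and those implied by $\lesssim$ and
$O(\cdot)$, do not depend on $\beta$ or on time. The symbol $o(1)$ refers to
$\beta\to\infty$.

\section{Results}\label{sec:results}

\subsection{Newtonian model}
Let $d\ge3$, and let $\Lambda\subset\R^d$ differ from a Bravais lattice in
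finitely many points. For mass-weighted displacements $u:\Lambda\to\R^m$ we
consider the energy
\begin{equation}\label{eq:energy}
\E(u)=\tfrac12\<Hu,u\>+\Phi(Bu).
\end{equation}
The operator $H$ is bounded and symmetric on $\ell^2$, has finite range, and
satisfies
\begin{equation}\label{eq:sob}
|v(\ell)|^2\lesssim\<Hv,v\>\qquad\text{for all }v\in\ell^2,\ \ell\in\Lambda .
\end{equation}
For a stable crystal in $d\geq3$ this follows from the discrete Sobolev
inequality. The \emph{core variable} $q=Bu\in\R^n$ consists of $n$ independent,
finitely supported linear functionals of $u$, and $\Phi\in C^3(\R^n)$ has bounded
second derivatives. Quadratic forms in $Bu$ can be moved between the two terms of
\eqref{eq:energy}, so the model includes impurities, vacancies and
interstitials. Newton's equations
\begin{equation}\label{eq:newton}
\ddot u=-Hu-B^*\nabla\Phi(Bu)
\end{equation}
have a globally Lipschitz right-hand side on $\ell^2$ with weight
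$(1+|\ell|)^{-d-1}$, and define a global flow there.

By \eqref{eq:sob} the matrix $G:=BH^{-1}B^*$ is finite. Under the constraint
$Bu=x$, the energy is minimised by $u_x:=H^{-1}B^*G^{-1}x$, with value
\[
U(x):=\tfrac12x\cdot G^{-1}x+\Phi(x).
\]
Critical points of $U$ correspond to equilibria of $\E$ of the same index.

For a bounded open set $\Omega\subset\R^n$, the \emph{Gibbs measure in $\Omega$}
is the following law of initial data. The components of $\dot u$ are independent
centred Gaussians of variance $1/\beta$. Independently, $u$ has density
proportional to $1_\Omega(Bu)e^{-\beta\Phi(Bu)}$ with respect to the centred
Gaussian field with covariance $(\beta H)^{-1}$. Thus $q(0)$ has density
proportional to $1_\Omega e^{-\beta U}$.

\subsection{Wells and Vineyard's rate}
Fix a level $E_*$. A \emph{well} is a bounded connected component $\Omega_a$ of
$\{U<E_*\}$ with the following properties.
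\begin{enumerate}[(i)]
\item $U$ attains its minimum over $\Omega_a$ at a single point $q_a$, and
$\nabla^2U(q_a)>0$.
\item $\partial\Omega_a$ contains a critical point of $U$. Every such point is a
non-degenerate index-1 saddle, and lies on the boundary of a second component of
$\{U<E_*\}$.
\end{enumerate}
Each of these finitely many saddles defines a \emph{channel} $\sigma$ out of
$a$. We denote the saddle by $q_\sigma$ and call the second component the
\emph{target} of $\sigma$. The Hessians of $\E$ are
\[
H_a:=H+B^*\nabla^2\Phi(q_a)B,\qquad H_\sigma:=H+B^*\nabla^2\Phi(q_\sigma)B .
\]
The negative spectrum of $H_\sigma$ is one simple eigenvalue $-\omega_\sigma^2$,
with unit eigenvector $\phi_\sigma$. The vector $b_\sigma:=B\phi_\sigma$
satisfies $b_\sigma\cdot\nabla^2U(q_\sigma)b_\sigma\le-\omega_\sigma^2$, and we
choose its sign so that $-b_\sigma$ points into $\Omega_a$. We set
\begin{equation}\label{eq:rate}
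\nu_\sigma:=\frac{\omega_\sigma}{2\pi}
\bigg(\frac{\det\nabla^2U(q_a)}{|\det\nabla^2U(q_\sigma)|}\bigg)^{1/2},\qquad
\K_\sigma:=\nu_\sigma e^{-\beta(E_*-U(q_a))},\qquad
\K_a:=\sum_{\sigma\text{ out of }a}\K_\sigma .
\end{equation}
These are the rates of infinite-volume HTST.

\begin{proposition}\label{pr:bdo}
In the model of \cite{BDO} with a quadratic homogeneous site potential,
$\K_\sigma$ is the limit of \eqref{eq:vin} as $N\to\infty$. In the notation used
there, $\K_\sigma=\K^{\rm HTST}/2\pi$.
\end{proposition}
\begin{proof} See \S\,\ref{sec:bdo}. \end{proof}

\subsection{Assumptions on the dynamics}
The first assumption concerns small oscillations in a well.

\smallskip\noindent\textbf{(DEC)}: The kernel
$C_a(t):=B\cos(t\sqrt{H_a})H_a^{-1}B^*$ belongs to $\A_\gamma$ for some
$\gamma\in(0,1)$.
\smallskip

It excludes localised linear modes which move the core. The usual van Hove
singularities in three dimensions produce the decay $|t|^{-3/2}$, which is
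admissible.

The second assumption concerns the orbits that leave a saddle. Let
$N(w):=\nabla\Phi(q_\sigma+w)-\nabla\Phi(q_\sigma)-\nabla^2\Phi(q_\sigma)w$.
Since $\|S_{H_\sigma}(t)\|\lesssim e^{\omega_\sigma t}$ for $t\geq0$, a
contraction argument on a half-line shows that
\begin{equation}\label{eq:unst}
u(t)-u_{q_\sigma}=\pm e^{\omega_\sigma t}\phi_\sigma
-\int_{-\infty}^tS_{H_\sigma}(t-s)B^*N(Bu(s)-q_\sigma)\,ds
\end{equation}
has a unique solution $u^\pm_\sigma$ with
$\|u^\pm_\sigma(t)-u_{q_\sigma}\|_{\ell^2}=O(e^{\omega_\sigma t})$ as
$t\to-\infty$. It solves \eqref{eq:newton} and has total energy $E_*$. Its core
variable could reach a saddle of level $E_*$ only with the whole crystal at rest
in that equilibrium, which uniqueness forbids. Hence
\begin{equation}\label{eq:stay}
Bu_\sigma^-(t)\in\overline{\Omega_a}\setminus\{\text{saddles on }\partial\Omega_a\}
\qquad\text{for all }t.
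\end{equation}

\noindent\textbf{(REL)}: For each channel $\sigma$ out of $a$, we have
$Bu^-_\sigma(t)\to q_a$ as $t\to+\infty$.
\smallskip

No rate of convergence is required. If (DEC) holds and $q_a$ is the only
critical point in the well, then (REL) can fail only if the defect supports a
non-radiating nonlinear oscillation; see Proposition~\ref{pr:rel}.

\subsection{Convergence to kinetic Monte Carlo}
Let $\M$ be a finite family of wells of level $E_*$, let $a_0\in\M$, and fix a
sufficiently small $r>0$. We read off the jumps from the trajectory
$q(t)=Bu(t)$. Put $\tau_0:=0$ and, as long as $a_i\in\M$,
\[
\tau_{i+1}:=\inf\{t>\tau_i:\dist(q(t),\Omega_{a_i})\ge r\}.
\]
Let $\sigma_{i+1}$ be the channel out of $a_i$ whose saddle is nearest to
$q(\tau_{i+1})$, and let $a_{i+1}$ be its target. The sequence stops when it
leaves $\M$.

The \emph{kMC process} waits in a well $a$ for an exponential time of rate
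$\K_a$, and then chooses the channel $\sigma$ with probability $\K_\sigma/\K_a$.
All choices are independent, and the process is stopped in the same way.

\begin{theorem}\label{th:main}
Suppose that all wells in $\M$ satisfy {\rm(DEC)} and {\rm(REL)}, and that $a_0$
minimises $U(q_a)$ over $\M$. Let $u$ solve \eqref{eq:newton} with initial data
drawn from the Gibbs measure in $\Omega_{a_0}$.

{\rm(1)} For every $I\in\mathbb N$, the sequence
$\big(\sigma_i,\ \K_{a_{i-1}}(\tau_i-\tau_{i-1})\big)_{i\le I}$ converges in law,
as $\beta\to\infty$, to the corresponding sequence of the kMC process, whose law
does not depend on $\beta$. In particular, taking $\M=\{a\}$,
\[
\P\big(\K_a\tau_1>t,\ \sigma_1=\sigma\big)\longrightarrow
e^{-t}\,\K_\sigma/\K_a .
\]

{\rm(2)} Suppose that all wells in $\M$ have the same depth
$\Delta=E_*-U(q_a)$, and fix $t,\varepsilon>0$. With probability tending to one,
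at time $te^{\beta\Delta}$ either the sequence has stopped, or $q$ is within
$\varepsilon$ of the minimum of the current well.
\end{theorem}
\begin{proof} The proof occupies \S\S\,\ref{sec:core}--\ref{sec:markov}.
\end{proof}

\subsection{Application to interstitial diffusion}
Consider a Bravais lattice $\Lambda\subset\R^3$ with $m=3$, and a translation
invariant finite-range operator $\Hhom$. As in \cite[\S\,3.2]{BDO}, its symbol
$\hat h(k)$ is real, symmetric and even, and $\hat h(k)\ge c|k|^2$ on the
Brillouin zone $\B$. We assume that the perfect crystal disperses.

\smallskip\noindent\textbf{(HOST)}: There is $\gamma\in(0,1)$ such that, for all
$\ell\in\Lambda$,
\[
\Chom_\ell(t):=\frac1{|\B|}\int_\B\cos\big(t\hat h(k)^{1/2}\big)\hat h(k)^{-1}
\cos(k\cdot\ell)\,dk\qquad\text{belongs to }\A_\gamma .
\]

We add an atom of mass $m_0$ at a position $X\in\R^3$, and take the energy
\begin{equation}\label{eq:int}
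\E(X,u)=\frac\kappa2\<\Hhom u,u\>+\sum_{\ell\in\Lambda}
\chi(X-\ell)\,\psi\big(X-\ell-u(\ell)\big).
\end{equation}
Here $\kappa$ is the stiffness of the host and $\psi\in C^3_c(\R^3)$ is any pair
potential. The function $\chi\in C_c^\infty$ equals one within distance $1$ of
the support of $\psi$. It acts as a neighbour list, and has no effect unless an
atom is displaced by more than $1$. The model is invariant under lattice
translations, and the anharmonic region travels with the interstitial. For large
$\kappa$ the energy is convex in $u$, and $\V(X):=\min_u\E(X,u)$ is a periodic
function. Our only further assumption is static.

\smallskip\noindent\textbf{(LAND)}: There are $E_*$, $\Delta$ and $R$ such that
each component of $\{\V<E_*\}$ is a well of $\V$, has depth $\Delta$ and diameter
at most $R$, and contains no critical point other than its minimum.

\begin{theorem}\label{th:int}
Assume {\rm(HOST)}. There is $\kappa_0=\kappa_0(\Hhom,\psi,\chi,m_0,R)$ such that,
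if $\kappa\ge\kappa_0$ and {\rm(LAND)} holds, then every well satisfies
{\rm(DEC)} and {\rm(REL)}. Start the Newtonian dynamics of \eqref{eq:int} from
the Gibbs measure conditioned on $X$ lying in a given well. Then, as
$\beta\to\infty$, the process $t\mapsto X(e^{\beta\Delta}t)$ converges in
finite-dimensional distributions to the continuous-time random walk on the minima
of these wells which jumps through each channel $\sigma$ at rate $\nu_\sigma$.
\end{theorem}

\begin{corollary}\label{co:bm}
Let $\Lambda=\Z^3$, and let $\Hhom$ be minus the nearest-neighbour Laplacian,
acting on each component. Let $\psi$ be a positive Gaussian, cut off smoothly and
radially at a sufficiently large distance, and let $\chi$ be radial. For all
large $\kappa$ the assumptions of Theorem~\ref{th:int} hold. The limit is the
simple random walk on the centres of the unit cubes, with a rate $\nu$ given by
\eqref{eq:rate} in each direction. As first $\beta\to\infty$ and then
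$T\to\infty$,
\[
\big(T^{-1/2}X(Te^{\beta\Delta}t)\big)_{0\le t\le1}\ \Longrightarrow\
\sqrt{2\nu}\times\text{standard Brownian motion}.
\]
\end{corollary}
\begin{proof}[Proofs] Both results are proved in \S\,\ref{sec:intproof}.
\end{proof}

In the original time units, the diffusion constant is $\nu e^{-\beta\Delta}$.
This is the Arrhenius law with Vineyard's prefactor.

\subsection{Conclusions and Discussion}\label{sec:concl}
Under (DEC) and (REL), the thermodynamic limit of HTST is the true jump rate of
the infinite crystal at low temperature. The transmission coefficient tends to
one, and the jumps are asymptotically Markovian. The following questions are not
settled here.
\begin{enumerate}
\item Anharmonic far field. We use the Gaussian structure of the incoming phonons
to decouple events that are exponentially far apart in time. For a fully
anharmonic crystal this step would require a new mixing estimate.
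\item Localised modes. A light impurity can vibrate above the phonon band, which
violates (DEC). Such a mode is damped only through its interaction with thermal
phonons, on a time scale which we do not analyse.
\item Fixed temperature. Corollary~\ref{co:bm} takes $\beta\to\infty$ first. It
does not give a central limit theorem at fixed $\beta$.
\end{enumerate}

\section{Reduction to the Core}\label{sec:core}

\subsection{Preliminaries}\label{sec:prelim}
In \S\S\,\ref{sec:core}--\ref{sec:markov} we work in the setting of
Theorem~\ref{th:main}, with one $\gamma$ for all wells. Channels are always
channels out of wells in $\M$. We make two normalisations.

First, $\nabla^2U(q_{a_0})>0$ implies $H_{a_0}\ge cH$. Moving a quadratic form
between the terms of \eqref{eq:energy}, we may assume $H=H_{a_0}$. This changes
neither the flow, nor $U$, nor the initial law. We then cut off $\Phi$ outside a
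large ball, so that $\Phi$ and its first three derivatives are bounded. The
orbits $u_\sigma^-$ are unaffected, by \eqref{eq:stay}, and so is the trajectory
until the jump sequence stops. The Gibbs measure without the factor $1_\Omega$ is
now a probability measure. From now on $\P$ refers to it.

Second, we append to $B$ those functionals $\<\phi_\sigma,\cdot\>$ which are
needed to achieve
\[
\phi_\sigma=B^*e_\sigma\qquad\text{for some }e_\sigma\in\R^n\text{ and all }\sigma .
\]
To justify this, note that for any $a\in\M$, with the original $B$,
\[
\phi_\sigma=-(H_a+\omega_\sigma^2)^{-1}B^*
\big(\nabla^2\Phi(q_\sigma)-\nabla^2\Phi(q_a)\big)b_\sigma .
\]
So $\phi_\sigma$ decays exponentially and lies in the domain of $H^{-1/2}$. Since
$H_a$ is bounded, the new entries of $C_a$ are convolutions of the old ones with
Schwartz functions, and (DEC) persists. Along any solution,
$y=\<\phi_\sigma,u-u_{q_\sigma}\>$ satisfies
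\begin{equation}\label{eq:y}
\ddot y-\omega_\sigma^2y=-b_\sigma\cdot N(q-q_\sigma).
\end{equation}
Along the orbits in (REL), $y$ is bounded, so it is the convolution of the
right-hand side with $-e^{-\omega_\sigma|t|}/2\omega_\sigma$. Hence (REL)
persists too. Finally, after a linear change of the new coordinates which
involves the old ones, the new $U$ is the old one plus a positive definite
quadratic form in the new coordinates. Thus wells and saddles correspond, and
$\nu_\sigma$ is unchanged. The same argument shows that $\nu_\sigma$ does not
depend on the choice of $B$. The times $\tau_i$ always refer to the original
coordinates.

\subsection{The integral equation}
Let $C:=C_{a_0}$, $K:=-C'=BS_HB^*$ and $K_a:=-C_a'$. These kernels have compactly
supported Fourier transforms, so that $K_a\in\A_\gamma$. We have $C(0)=G$,
$C(t)=\int_t^\infty K$, and
\[
|C(t)|+\int_t^\infty|K|\lesssim(1+t)^{-\gamma}\qquad(t\ge0).
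\]
By Duhamel's formula,
\begin{equation}\label{eq:volt}
q=F-K\star\nabla\Phi(q),\qquad
F(t)=B\big(\cos(t\sqrt H)u(0)+S_H(t)\dot u(0)\big).
\end{equation}
The first equation has a unique solution for every continuous $F$, and we call
$F$ the \emph{forcing} of $q$. The constant solution $q_a$ has forcing
$F_a:=CG^{-1}q_a=-C\nabla\Phi(q_a)$, and we define $F_\sigma$ in the same way.

The shifted path $q(s+\cdot)$ has forcing
\[
F^s(t)=F(s+t)-\int_0^sK(s+t-s')\nabla\Phi(q(s'))\,ds'.
\]
Since $\nabla\Phi$ is bounded and Lipschitz, we obtain for $s,t\geq0$
\begin{align}
|F^s(t)-F(s+t)|&\lesssim(1+t)^{-\gamma},\label{eq:mem1}\\
|F^s(t)-F(s+t)-F_a(t)|&\lesssim\delta+S^{-\gamma}\qquad
\text{if }|q-q_a|\le\delta\text{ on }[s-S,s]\subset[0,s].\label{eq:mem2}
\end{align}

For $x\in\R^n$ and a continuous path $f$, let
\[
Q[x,f]:=\text{the solution with forcing }f+CG^{-1}(x-f(0)).
\]
Under the Gaussian reference measure, $F$ is a stationary Gaussian process, and
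$F-CG^{-1}F(0)$ is independent of $F(0)=q(0)$. The Gibbs factor involves only
$q(0)$. Under $\P$ we may therefore write
\begin{equation}\label{eq:rep}
q=Q[x,\xi],
\end{equation}
where $x$ has density $Z_\beta^{-1}e^{-\beta U}$ and $\xi$ is an independent,
centred, stationary Gaussian process with covariance $\beta^{-1}C(t-s)$. Note
that $\dot q(0)=\dot\xi(0)$.

\begin{lemma}\label{le:stat}
Under $\P$ the process $q$ is stationary.
\end{lemma}
\begin{proof} See \S\,\ref{sec:stat}. \end{proof}

We will also use a standard bound. If $\zeta$ is a centred Gaussian process with
$\Ex|\zeta|^2+\Ex|\dot\zeta|^2\le s^2$ on an interval of length $L\geq1$, then
\begin{equation}\label{eq:gauss}
\P(\sup|\zeta|>\lambda)\lesssim L\,e^{-c\lambda^2/s^2}.
\end{equation}
It follows from the Gaussian tail of the $H^1$ norm on each unit interval.

\subsection{Dividing surfaces and flux}
The eigenvalue equation for $\phi_\sigma=B^*e_\sigma$ gives
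\begin{equation}\label{eq:eb}
\nabla^2U(q_\sigma)b_\sigma=-\omega_\sigma^2e_\sigma,\qquad
e_\sigma\cdot b_\sigma=1 .
\end{equation}
Hence $\nabla^2U(q_\sigma)$ is positive definite on $e_\sigma^\perp$. Put
$y_\sigma(x):=e_\sigma\cdot(x-q_\sigma)$ and
\[
\Gamma_\sigma:=\{x:y_\sigma(x)=0,\ |x-q_\sigma|\le r_0\},
\]
with $r_0$ so small that $q_\sigma$ is the only minimum point of $U$ on
$\Gamma_\sigma$. Near $q_\sigma$ the set $\{U\le E_*\}$ consists of two cone-like
pieces, one on each side of $\Gamma_\sigma$, which meet only at $q_\sigma$. Near
any other point of $\partial\Omega_a$ it coincides with $\overline{\Omega_a}$.
Let
\[
D_a:=\{\dist(\cdot,\Omega_a)<r_1,\ U<E_*+\varepsilon_0\}\setminus
\bigcup_{\sigma\text{ out of }a}\{y_\sigma\ge0,\ |x-q_\sigma|\le r_0\}.
\]
Choosing $r_1\ll\min(r,r_0)$ and then $\varepsilon_0$ small, we obtain the
following by compactness. The $D_a$ are disjoint open sets, and $D_a$ contains
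the set in \eqref{eq:stay}. Near $q_\sigma$ it coincides with
$\{y_\sigma<0\}$. The only minimum point of $U$ on $\overline{D_a}$ is $q_a$.
Finally,
\begin{equation}\label{eq:bdry}
\partial D_a\subset\{U=E_*+\varepsilon_0\}\cup
\bigcup_{\sigma\text{ out of }a}\Gamma_\sigma .
\end{equation}
Put $\pi_a:=\P(q(0)\in D_a)$. By Laplace's method, any fixed neighbourhood of
$q_a$ in $D_a$ has probability $(1+o(1))\pi_a$, and the initial law in
Theorem~\ref{th:main} differs from $\P(\,\cdot\mid q(0)\in D_{a_0})$ by $o(1)$ in
total variation.

A \emph{$\sigma$-crossing} is a time $t$ with $q(t)\in\Gamma_\sigma$ and
$e_\sigma\cdot\dot q(t)>0$. A real process with $C^1$ paths and bounded one-time
densities almost surely has no zero at which its derivative vanishes
(Bulinskaya's lemma \cite[Ch.~1]{AW}). So an exit from $D_a$ through
$\Gamma_\sigma$ is almost surely a $\sigma$-crossing.

Let $\P^\sigma$ be the law of $Q[x,\xi]$ when $x$ has density proportional to
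$e^{-\beta U}$ on $\Gamma_\sigma$ and, independently, the law of $\xi$ is
weighted by $(e_\sigma\cdot\dot\xi(0))_+$ and normalised.

\begin{lemma}\label{le:flux}
Let $\sigma$ be a channel out of $a$. There is
$J_\sigma=(1+o(1))\pi_a\K_\sigma$ such that, for every interval $\mathcal I$ and
every measurable $g\ge0$,
\begin{equation}\label{eq:rice}
\Ex\sum_{\sigma\text{-crossings }t\in\mathcal I}g(q(t+\cdot))
=|\mathcal I|\,J_\sigma\,\Ex^\sigma g(q).
\end{equation}
All $J_\sigma$ are comparable to $J:=\pi_{a_0}\K_{a_0}$, and $J\ge e^{-c\beta}$.
The probability that $q$ meets $\partial D_a\cap\{U=E_*+\varepsilon_0\}$ in a
given unit time interval is $o(J)$.
\end{lemma}
\begin{proof} See \S\,\ref{sec:stat}. \end{proof}

\section{Trajectory Estimates}\label{sec:traj}

\subsection{Stability of a minimum}
\begin{lemma}\label{le:min}
There is $\delta_0>0$ with the following properties. Let $a\in\M$, and let $q,q'$
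have forcings $F,F'$ on $[0,T]$. Norms are supremum norms on $[0,T]$, and the
constants do not depend on $T$ or $\theta$.
\begin{enumerate}[\rm(i)]
\item $\|F-F_a\|\lesssim\|q-q_a\|$. If $\|F-F_a\|\le\delta_0$, then also
$\|q-q_a\|\lesssim\|F-F_a\|$.
\item Let $\rho(t):=\theta+(1+t)^{-\gamma}$ with $\theta\geq0$. If
$\|q-q_a\|,\|q'-q_a\|\le\delta_0$, then
$\|(q-q')/\rho\|\lesssim\|(F-F')/\rho\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M:=\nabla^2\Phi(q_a)$, $h:=q-q_a$ and
$N_a(h):=\nabla\Phi(q_a+h)-\nabla\Phi(q_a)-Mh$. Then
\[
h=F-F_a-K\star\big(Mh+N_a(h)\big),
\]
which gives the first bound. Duhamel's formula for $H$ and $H_a$ yields
$K=K_a+K_a\star MK$. Applying $I-K_a\star M$ to the equation, we obtain
\[
h=(F-F_a)-K_a\star M(F-F_a)-K_a\star N_a(h).
\]
Now $K_a\in L^1$ and $|N_a(h)-N_a(h')|\lesssim(|h|+|h'|)|h-h'|$, so (i) follows by
a continuity argument. Since $\rho(t-s)\le(1+s)^\gamma\rho(t)$, we have
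$|K_a|\star\rho\lesssim\rho$. Subtracting the equations for $q$ and $q'$ and
absorbing the nonlinear term proves (ii).
\end{proof}

\subsection{Typical crossings}
We introduce the scales
\begin{equation}\label{eq:scales}
T_\beta:=\frac{\log\beta}{\min_\sigma\omega_\sigma},\qquad
\theta:=\beta^{-p},\qquad L_0:=(\beta/\theta)^{4/\gamma},\qquad L:=L_0^2 .
\end{equation}
A small constant $\delta>0$ and the exponent $p\geq1$ will be fixed in
Lemma~\ref{le:comp}. Let $\sigma$ be a channel out of $a$. A $\sigma$-crossing at
time $0$ is \emph{regular} if the following hold.
\begin{enumerate}[(a)]
\item $q(t)\in D_a$ on $[-L,0)$. Moreover $|q(t)-q_a|\le\delta$ on
$[-L,-T_\beta]$, and $\dist(q(t),D_a^c)\ge\beta^{-1}$ on $[-T_\beta,-1]$.
\item $|q(t)-q_\sigma|\le\beta^{-1/4}$ on $[-1,1]$, and
$y_\sigma(q(1))\ge\beta^{-1}$.
\item After time $0$, $q$ first reaches distance $r$ from $\Omega_a$ before time
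$T_\beta$, at a point whose nearest saddle on $\partial\Omega_a$ is $q_\sigma$.
If the target $a'$ of $\sigma$ belongs to $\M$, then $q(t)\in D_{a'}$ on $(0,L]$.
\end{enumerate}
Regular crossings at other times are defined by translation.

\begin{proposition}\label{pr:reg}
For any $\delta>0$ and $p\geq1$, the crossing at time $0$ is regular with
$\P^\sigma$-probability $1-o(1)$.
\end{proposition}
\begin{proof}
We drop the index $\sigma$ from $\omega,b,e$. Put $w:=q-q_\sigma$,
$y:=e\cdot w$ and $A:=\dot y(0)/2\omega$. Under $\P^\sigma$ the variable
$\sqrt\beta\,\dot y(0)$ has a fixed Rayleigh law. The weight defining
$\P^\sigma$ is bounded in $L^2$, so \eqref{eq:gauss} and the Cauchy--Schwarz
inequality control $\xi$. Laplace's method controls $x$. With probability
$1-o(1)$ we therefore have
\begin{equation}\label{eq:typ}
|x-q_\sigma|+\sup_{|t|\le L}|\xi(t)|+A\le\beta^{-1/2}\log\beta,\qquad
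A\ge\beta^{-1/2}/\log\beta .
\end{equation}
We show that \eqref{eq:typ} implies regularity for large $\beta$. Define $T$ by
$Ae^{\omega T}=1$, so that $T=(2\omega)^{-1}\log\beta+O(\log\log\beta)$. For any
fixed $T_1>0$ we have $T+T_1\le T_\beta$ when $\beta$ is large.

\emph{Step 1: Linearisation.} Let $M:=\nabla^2\Phi(q_\sigma)$ and
$K^{\rm s}:=BS_{H_\sigma}B^*$. Since $H_\sigma\ge0$ on $\phi_\sigma^\perp$,
\[
K^{\rm s}(t)=\omega^{-1}\sinh(\omega t)\,b\otimes b+K^\perp(t),\qquad
|K^\perp(t)|\lesssim t,\qquad e\cdot K^\perp=0 .
\]
Duhamel's formula about the saddle gives $w=\Fl-K^{\rm s}\star N(w)$. Here $\Fl$
is the core variable of the linearised solution with the same initial data, so
$e\cdot\Fl=2A\sinh\omega t$. Comparing with the free evolution, we also have
$\Fl=\tilde F-K^{\rm s}\star M\tilde F$, where $\tilde F:=F-F_\sigma$. Hence
\[
\Fl=2A\sinh(\omega t)\,b+(I-b\otimes e)\tilde F-K^\perp\star M\tilde F .
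\]
By \eqref{eq:typ}, $|\tilde F|\lesssim\beta^{-1/2}\log\beta$ on $[0,L]$, and thus
\[
|\Fl(t)-Ae^{\omega t}b|\le\varrho:=\beta^{-1/2}\log^4\beta\qquad
\text{on }[0,T_\beta].
\]

\emph{Step 2: The trajectory follows $u^+_\sigma$.} By \eqref{eq:unst}, the
function $w^+(t):=Bu^+_\sigma(t-T)-q_\sigma$ satisfies
\[
w^+(t)=Ae^{\omega t}b-\int_{-\infty}^tK^{\rm s}(t-s)N(w^+(s))\,ds,\qquad
|w^+(t)|\lesssim Ae^{\omega t}\quad(t\le T+T_1).
\]
The part of the integral over $s<0$ is $O(A^2e^{\omega t})$. Let
$\mu:=|w-w^+|$. As long as $t\le T+T_1$ and $\mu(t)\le\varrho+Ae^{\omega t}$, we
obtain
\[
\mu(t)\le\varrho+ce^{\omega t}g(t),\qquad
g(t):=A^2+\int_0^te^{-\omega s}(\varrho+Ae^{\omega s})\mu(s)\,ds .
\]
Therefore $g'\le\varrho^2e^{-\omega t}+A\varrho+c(\varrho+Ae^{\omega t})g$. The
coefficient of $g$ has bounded integral over $[0,T+T_1]$, so Gronwall's
inequality gives $g\lesssim\varrho^2$. Since $\varrho^2=o(A)$, the assumed bound
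on $\mu$ is strictly improved, and it holds up to time $T+T_1$. In particular
\begin{equation}\label{eq:shadow}
\sup_{[0,T+T_1]}|w-w^+|\lesssim\varrho^2/A=o(1).
\end{equation}

\emph{Step 3: No recrossing.} On $[0,T]$ we have
$|w|\lesssim\varrho+Ae^{\omega t}$. Using \eqref{eq:y} and
$\sinh\omega(t-s)\le e^{-\omega s}\sinh\omega t$, we find
\[
|y(t)-2A\sinh\omega t|\lesssim(\varrho^2+A^2e^{\omega t})\sinh\omega t .
\]
For a large constant $T_0$ this yields
\begin{equation}\label{eq:sign}
y(t)\ge A\sinh\omega t,\qquad|w(t)|\lesssim e^{-\omega T_0}
\qquad\text{on }[0,T-T_0].
\end{equation}
This proves (b) for $t\geq0$. The orbit $Bu_\sigma^+$ leaves $q_\sigma$ in the
direction $b$, which points into the interior of the cone opposite to
$\Omega_a$. For small $r$ it thus reaches distance $2r$ from $\Omega_a$ while
staying within $O(r)$ of $q_\sigma$. By \eqref{eq:shadow}, the first part of (c)
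follows.

\emph{Step 4: Relaxation.} Suppose that $a'\in\M$. Then $u_\sigma^+$ is the orbit
in (REL) for the reversed channel. Take $T_0$ large. By \eqref{eq:sign}, $q$ lies
in $D_{a'}$ on $(0,T-T_0]$, at distance at least $\beta^{-1}$ from the complement
once $t\ge1$. On $[T-T_0,T+T_1]$ it is $o(1)$-close to a fixed compact subset of
$D_{a'}$, by \eqref{eq:stay} and \eqref{eq:shadow}.

Given $\delta'>0$ and $S>0$, (REL) allows us to choose $T_1$ such that
$|q-q_{a'}|\le\delta'$ on $[s-S,s]$, where $s:=T+T_1$. By \eqref{eq:typ} and the
decay of $C$, we have $F=o(1)$ on $[s,L]$. So \eqref{eq:mem2} gives
$|F^s-F_{a'}|\lesssim\delta'+S^{-\gamma}+o(1)$ on $[0,L-s]$. If $\delta'$ is small
and $S$ is large, Lemma~\ref{le:min}(i) keeps $q$ in $D_{a'}$ and within $\delta$
of $q_{a'}$ on $[s,L]$. This proves (c).

Finally, $q(-t)$ satisfies the same bounds \eqref{eq:typ} with $\phi_\sigma$
replaced by $-\phi_\sigma$. Steps 1--4, with $u_\sigma^-$ and $a$ in place of
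$u_\sigma^+$ and $a'$, prove (a) and the rest of (b).
\end{proof}

\subsection{Crossings are determined by the incoming field}
Let $\sigma$ be a channel out of $a$. Define $\SS_\sigma$ as the set of
continuous paths $f$ on $[0,L-2L_0]$ with the following property: for every $x'$
with $|x'-q_a|\le\delta$, the path $Q[x',f]$ leaves $D_a$ during $[0,L-2L_0]$, and
its first exit is through $\Gamma_\sigma$. For $\lambda>0$, put
\[
\SS_\sigma(\lambda):=\{f:\dist_\infty(f,\SS_\sigma^c)>\lambda\}.
\]
These sets are open in the supremum norm, and they are disjoint for different
channels out of the same well. Longer paths are tested by restriction. We divide
time into blocks $[t_j,t_{j+1}]$, where $t_j:=jL$ and $j\ge0$.

\begin{lemma}\label{le:comp}
One can fix $\delta$ and $p$ so that the following holds for large $\beta$. If
$|x|+|\xi(0)|\le\beta$ and $q=Q[x,\xi]$ has a regular $\sigma$-crossing at a time
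$t_*\in[t_j+2L_0,t_{j+1}-2L_0]$, then $\xi(t_j+L_0+\cdot)\in\SS_\sigma(4\theta)$.
\end{lemma}
\begin{proof}
Put $s:=t_j+L_0$ and $t':=t_*-s-T_\beta\ge L_0/2$. Let $|x'-q_a|\le\delta$ and
$\|f-\xi(s+\cdot)\|_\infty\le5\theta$. Let $q':=Q[x',f]$, with forcing $F'$. We
must show that $q'$ first leaves $D_a$ through $\Gamma_\sigma$, by time $L-2L_0$.

Since $\beta L_0^{-\gamma}\le\theta$, we have $F(s+t)=\xi(s+t)+O(\theta)$ for
$t\ge0$. By (a), $|q-q_a|\le\delta$ on $[t_j,s+t']$. Hence \eqref{eq:mem2} with
$S=L_0$ gives $F^s-\xi(s+\cdot)-F_a=O(\delta)$, while Lemma~\ref{le:min}(i) gives
$F^s-F_a=O(\delta)$ on $[0,t']$. Therefore $\xi(s+\cdot)$ and $f$ are $O(\delta)$
on $[0,t']$, and so is
\[
F'-F_a=f+CG^{-1}(x'-q_a-f(0)).
\]
The implied constants do not depend on $\delta$ or $p$. We fix $\delta\le\delta_0$
so small that Lemma~\ref{le:min}(i) keeps $q'$ in $D_a$ and within $\delta_0$ of
$q_a$ on $[0,t']$.

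By \eqref{eq:mem1}, $|F'-F^s|\lesssim\rho$ on $[0,L-2L_0]$, where
$\rho(t)=\theta+(1+t)^{-\gamma}$. Lemma~\ref{le:min}(ii) shows that
$h:=q'-q(s+\cdot)$ satisfies $|h|\lesssim\rho$ on $[0,t']$. For $t\geq t'$ we have
$\rho(t)\lesssim\theta$, and \eqref{eq:volt} gives
\[
|h(t)|\lesssim\rho(t)+(|K|\star\rho)(t)+\int_{t'}^t|h|
\lesssim\theta+\int_{t'}^t|h| .
\]
By Gronwall's inequality, $|h|\lesssim\theta e^{cT_\beta}=\beta^{c'-p}$ on
$[t',t'+T_\beta+1]$, with $c'$ independent of $p$. We fix $p:=c'+3$, so that
$|h|\le\beta^{-2}$ there.

By (a), $q'$ remains in $D_a$ until time $t'+T_\beta-1$. By (b), it spends the
next two time units within $2\beta^{-1/4}$ of $q_\sigma$, where
$D_a=\{y_\sigma<0\}$, and it ends with $y_\sigma>0$. So its first exit is through
$\Gamma_\sigma$, before time $t_*-s+1\le L-2L_0$.
\end{proof}

\section{Markov Limit}\label{sec:markov}

\subsection{Decoupling of the blocks}
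We approximate $\xi$ on each block in two ways. One approximation is independent
of those for the other blocks. The other is independent of the position of the
core at the start of the block.

\begin{lemma}\label{le:dec}
On an enlarged probability space there are processes $\xi^j$ and $\tilde\xi^j$,
$j\geq0$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The $\xi^j(t_j+\cdot)$ are independent copies of $\xi$, and this family is
independent of $x$.
\item On $[0,\infty)$, $\tilde\xi^j(t_j+\cdot)$ has the law of $\xi$ and is
independent of $q(t_j)$.
\item For each $j$, outside an event of probability $O(e^{-\beta^2})$, we have
$|x|+|\xi(0)|\le\beta$ and
\[
|\xi^j-\xi|\le\theta,\qquad|\tilde\xi^j-\xi|\le\theta
\qquad\text{on }[t_j+L_0,t_{j+1}-L_0].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $\hat C(\omega)$ is real, symmetric, non-negative, even and compactly
supported. It is $\gamma$-H\"older because $C\in\A_\gamma$. Define $g$ by
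$\hat g=\hat C^{1/2}$. The matrix square root is $\frac12$-H\"older, so $\hat g$
and $\omega\hat g$ are $\frac\gamma2$-H\"older with compact support. They
therefore belong to $H^{\gamma/4}$, and
\[
\int_{|t|>L_0}\big(|g|^2+|g'|^2\big)\,dt\lesssim L_0^{-\gamma/2}
=\theta^2/\beta^2 .
\]
Let $W,W^0,W^1,\dots$ be independent $\R^n$-valued white noises, independent of
$x$. We realise $\xi$ as $\xi(t)=\beta^{-1/2}\int g(t-s)\,dW(s)$. We define
$\xi^j$ by the same formula, with $W$ replaced by $W^j$ outside $[t_j,t_{j+1}]$.
Then (i) holds. On $[t_j+L_0,t_{j+1}-L_0]$, the difference $\xi^j-\xi$ and its
derivative have variance $O(\theta^2/\beta^3)$. So \eqref{eq:gauss} gives the
first estimate in (iii).

Let $\zeta_j$ be a further independent centred Gaussian vector with covariance
$G/\beta$, and put
\[
\tilde\xi^j(t_j+t):=F^{t_j}(t)+C(t)G^{-1}\big(\zeta_j-q(t_j)\big),\qquad t\ge0 .
\]
By \eqref{eq:volt}, $F^{t_j}$ is the same function of $q(t_j+\cdot)$ as $F$ is of
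$q$. By Lemma~\ref{le:stat}, the pair $(q(t_j),F^{t_j}-CG^{-1}q(t_j))$ therefore
has the law of $(x,\xi-CG^{-1}\xi(0))$. This proves (ii). The vectors $x$,
$\xi(0)$, $q(t_j)$ and $\zeta_j$ have norm at most $\beta/2$, except with
probability $O(e^{-c\beta^3})$. In that case \eqref{eq:mem1} gives
$|\tilde\xi^j-\xi|\lesssim\beta L_0^{-\gamma}=o(\theta)$ after time $t_j+L_0$.
\end{proof}

\subsection{A single block}
For a channel $\sigma$ out of $a$, consider the events
\begin{align*}
E_j^\sigma&:=\{q\text{ has a regular $\sigma$-crossing in }
[t_j+2L_0,t_{j+1}-2L_0]\},\\
R_j^\sigma&:=\{\xi^j(t_j+L_0+\cdot)\in\SS_\sigma(3\theta)\}.
\end{align*}
The first refers to the true trajectory. The second depends only on $\xi^j$. We
call an event in block $j$ \emph{negligible} if its probability is $o(JL)$,
uniformly in $j$. The exceptional event in Lemma~\ref{le:dec} is negligible,
since $J\ge e^{-c\beta}$.

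\begin{proposition}\label{pr:block}
We have $\P(R_j^\sigma)=(1+o(1))\K_\sigma L$. The events $E_j^\sigma$ and
$\{q(t_j)\in D_a\}\cap R_j^\sigma$ differ by a negligible event.
\end{proposition}
\begin{proof}
By (a), a block contains at most one regular $\sigma$-crossing, and $E_j^\sigma$
implies $q(t_j)\in D_a$. Lemma~\ref{le:flux} and Proposition~\ref{pr:reg} give
\begin{equation}\label{eq:PE}
\P(E_j^\sigma)=(1-o(1))J_\sigma L .
\end{equation}
If $|x-q_a|\le\delta$ and $\xi\in\SS_\sigma(\theta)$, then $q$ almost surely has a
$\sigma$-crossing in $[0,L]$. These two conditions are independent, and the first
has probability $(1+o(1))\pi_a$. So \eqref{eq:rice} yields
\begin{equation}\label{eq:PS}
\pi_a\,\P\big(\xi\in\SS_\sigma(\theta)\big)\le(1+o(1))J_\sigma L .
\end{equation}
By Lemmas~\ref{le:comp} and \ref{le:dec}(iii), up to negligible events,
\[
E_j^\sigma\ \subset\ \{q(t_j)\in D_a\}\cap R_j^\sigma\ \subset\
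\{q(t_j)\in D_a\}\cap\{\tilde\xi^j(t_j+L_0+\cdot)\in\SS_\sigma(\theta)\}.
\]
By Lemma~\ref{le:dec}(ii), the probability of the last event is the left-hand
side of \eqref{eq:PS}. In view of \eqref{eq:PE}, all three events have
probability $(1+o(1))J_\sigma L$, and so they differ by negligible events.

For $j=0$ the middle event has probability $\pi_a\P(R_0^\sigma)$, by
Lemma~\ref{le:dec}(i). Since $J_\sigma=(1+o(1))\pi_a\K_\sigma$ and
$\P(R_j^\sigma)$ does not depend on $j$, the first claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Define $Y_0:=a_0$. If $Y_j=a\in\M$ and $R_j^\sigma$ occurs for some channel
$\sigma$ out of $a$, which is then unique, we say that $Y$ jumps through
$\sigma$, and let $Y_{j+1}$ be the target. Otherwise we put $Y_{j+1}:=Y_j$. By
Lemma~\ref{le:dec}(i) and Proposition~\ref{pr:block}, $Y$ is a Markov chain,
independent of $q(0)$. It jumps through $\sigma$ with probability
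$(1+o(1))\K_\sigma L$ per step.

Call block $j$ \emph{bad} if one of the following occurs in it, for some
$a\in\M$ and some $\sigma$ out of $a$:
\begin{itemize}
\item $q$ meets $\partial D_a\cap\{U=E_*+\varepsilon_0\}$;
\item there is a $\sigma$-crossing which is not regular, or which lies within
$2L_0$ of an end of the block;
\item exactly one of $E_j^\sigma$ and $\{q(t_j)\in D_a\}\cap R_j^\sigma$ holds.
\end{itemize}
By Lemma~\ref{le:flux} and Propositions~\ref{pr:reg} and \ref{pr:block}, this is
a negligible event. Fix $T>0$. The probability that a bad block meets
$[0,T/\K_{a_0}]$ is at most
\[
\Big(\frac{T}{\K_{a_0}L}+1\Big)\,o(JL)=o(\pi_{a_0}).
\]
Conditionally on $q(0)\in D_{a_0}$, it is therefore $o(1)$.

Suppose that block $j$ is not bad and that $q(t_j)\in D_a$, where
$a=Y_j\in\M$. By \eqref{eq:bdry} there are two cases. In the first, $q$ stays in
$D_a$ throughout the block. Then no $E_j^\sigma$ with $\sigma$ out of $a$ occurs,
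so $Y$ does not jump, and no $\tau_i$ falls in the block. In the second, the
first exit of $q$ from $D_a$ is a regular $\sigma$-crossing and $E_j^\sigma$
occurs. Then $Y$ jumps through $\sigma$. By (c), exactly one $\tau_i$ falls in
the block, $\sigma_i=\sigma$, and $q(t_{j+1})\in D_{Y_{j+1}}$ if
$Y_{j+1}\in\M$.

By induction, with conditional probability $1-o(1)$, the true trajectory and $Y$
jump through the same channels in the same blocks up to time $T/\K_{a_0}$. For
each $a\in\M$ we have $\K_aL\to0$. So the geometric holding times of $Y$,
multiplied by $\K_aL$, converge to independent standard exponential variables,
and the discrepancy of at most $2L$ in a holding time vanishes after rescaling.
Since $\K_a\gtrsim\K_{a_0}$ for all $a\in\M$, the first $I$ jumps of $Y$ (or all
of them, if it stops earlier) occur before time $T/\K_{a_0}$ with probability
tending to one as $T\to\infty$, uniformly in $\beta$. This proves (1).

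In the setting of (2), the chain $Y$ has no jump in the block containing
$te^{\beta\Delta}$, with probability $1-o(1)$. Then
$q(te^{\beta\Delta})\in D_a$ for the current well $a$, unless the sequence has
stopped. By stationarity and Laplace's method, the $\P$-probability that
$q(te^{\beta\Delta})$ lies in $D_a$ but not within $\varepsilon$ of $q_a$ is
$o(\pi_a)$. The wells have equal depth, so this is $o(\pi_{a_0})$, and (2)
follows. \qed

\section{Radiation Damping}\label{sec:rad}

\subsection{Non-radiating motions}
We now allow finitely many coordinates $X$ of mass $m_0$, possibly none, which do
not enter the harmonic part:
\[
\E(X,u)=\tfrac12\<Hu,u\>+\Phi(X,Bu).
\]
Adding and subtracting $\frac12m_0|X|^2$ brings this into the form
\eqref{eq:energy}. In this section we write $v=Bu$, $q=(X,v)$ and
$f=-\nabla_v\Phi(q)$. The kernels $C(t)=B\cos(t\sqrt H)H^{-1}B^*$ and $K=-C'$, and
$G=C(0)$, refer to the present $H$. We assume $C\in L^1$, so that also
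$K\in L^1$. A \emph{non-radiating motion} is a path $q$ on $\R$, bounded together
with its derivative, such that
\begin{equation}\label{eq:nonrad}
m_0\ddot X=-\nabla_X\Phi(q),\qquad v=K^+*f,\qquad C*\dot f=0 .
\end{equation}

\begin{proposition}\label{pr:rel}
Suppose that $q_a$ is the only critical point in $\Omega_a$, and that all
non-radiating motions with values in $\overline{\Omega_a}$ are constant. Then
{\rm(REL)} holds.
\end{proposition}

With no coordinates $X$ and with $H=H_a$, this applies to any well satisfying
(DEC).

\begin{proof}
Consider the orbit in (REL). By \eqref{eq:stay} and conservation of energy, $q$,
$\dot q$ and $\ddot q$ are bounded. Also $\dot f$ decays exponentially as
$t\to-\infty$. Duhamel's formula from $-\infty$, together with
$\int_0^\infty K=G$, gives $v=K^+*f$. The field
$Z:=\sqrt H(u-H^{-1}B^*f)+i\dot u$ vanishes at $-\infty$ and satisfies
$\dot Z=-i\sqrt HZ-H^{-1/2}B^*\dot f$. With $g_t:=\dot f1_{(-\infty,t]}$, it
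follows that
\[
\|Z(t)\|^2=\iint g_t(s)\cdot C(s-s')g_t(s')\,ds\,ds'
\ \ge\ \|\hat C\|_\infty^{-1}\,\|C*g_t\|_{L^2}^2,
\]
by Plancherel's theorem and $\hat C\ge0$. Fatou's lemma gives
\begin{equation}\label{eq:radiated}
\|C*\dot f\|_{L^2}^2\lesssim\liminf_{t\to\infty}\|Z(t)\|^2 .
\end{equation}
Conservation of energy reads
\begin{equation}\label{eq:cons}
E_*=\tfrac12m_0|\dot X|^2+\tfrac12\|Z\|^2+\Phi(q)+f\cdot v-\tfrac12f\cdot Gf,
\end{equation}
so $Z$ is bounded. Thus $C*\dot f$ is square integrable. Being uniformly
continuous, it tends to zero at infinity.

Any sequence of translates $q(t_n+\cdot)$ with $t_n\to\infty$ has a subsequence
converging in $C^1_{\rm loc}$. By dominated convergence the limit satisfies
\eqref{eq:nonrad}, and so it is constant. A constant solution has
$\nabla_X\Phi=0$ and $v=Gf$, that is, it is a critical point of $U$. There are
finitely many of these in $\overline{\Omega_a}$. Hence $q(t)$ converges to one of
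them, and $\dot q(t)\to0$.

If the limit were a saddle, the last three terms of \eqref{eq:cons} would tend to
$E_*$, and hence $Z(t)\to0$. By \eqref{eq:radiated}, the orbit itself would be a
non-radiating motion. It is not constant, so this is impossible. The limit is
therefore $q_a$.
\end{proof}

\subsection{A stiff host}
In the rest of this section $H=\kappa\Hhom$, and $B$ is the restriction to a
finite set $\mathcal C$ of sites. The blocks of $C$ are then
$\kappa^{-1}\Chom_{\ell-\ell'}(\sqrt\kappa\,t)$. The next lemma says that long
sound waves respond, to leading order, only to the total force on the lattice.

\begin{lemma}\label{le:low}
Near $\omega=0$, the Fourier transform of $\Chom_\ell$ is smooth and even. Its
value at $0$ is a positive definite matrix $A_0$ which does not depend on $\ell$.
\end{lemma}
\begin{proof} See \S\,\ref{sec:low}. \end{proof}

\begin{lemma}\label{le:rigid}
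Assume {\rm(HOST)}. Given $\mathcal C$, $m_0$ and $c_1$, the following holds for
all large $\kappa$. Let $X,v,f$ be bounded $C^1$ functions on $\R$ with bounded
derivatives, such that
\[
m_0\ddot X=-\sum_{\ell\in\mathcal C}f_\ell,\qquad v=K^+*f,\qquad
C*\dot f=0,\qquad|\dot f|\le c_1(|\dot X|+|\dot v|).
\]
Then $X$, $v$ and $f$ are constant.
\end{lemma}
\begin{proof}
First take $\kappa=m_0=1$. Write $\Sigma f:=\sum_\ell f_\ell$, and let $C_0$ be
one block row of $C$. By Lemma~\ref{le:low}, $\hat C_0$ is smooth and even near
zero, and $\hat C_0(0)=A_0\Sigma$. Let $\vartheta$ be a Schwartz function whose
Fourier transform is even, equals one near zero, and has small support. Define
\[
\hat\Theta(\omega):=\omega^{-2}
\big(\Sigma-\hat\vartheta(\omega)A_0^{-1}\hat C_0(\omega)\big).
\]
This function is smooth and equals $\Sigma/\omega^2$ for large $|\omega|$, so
$\Theta\in L^1$. We have
\[
(X-\Theta*f)''=-\vartheta*A_0^{-1}C_0*f .
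\]
The right-hand side is constant, because $C*\dot f=0$. A bounded function with
constant second derivative is constant. Hence $\dot X=\Theta*\dot f$.

For general $\kappa$ and $m_0$, we apply this to the functions
$\kappa m_0X(t/\sqrt\kappa)$ and $f(t/\sqrt\kappa)$. We obtain
$\|\dot X\|_\infty\le(\kappa m_0)^{-1}\|\Theta\|_{L^1}\|\dot f\|_\infty$. By
scaling, $\|K^+\|_{L^1}\lesssim\kappa^{-1}$, so that
$\|\dot v\|_\infty\lesssim\kappa^{-1}\|\dot f\|_\infty$. The last hypothesis now
gives $\|\dot f\|_\infty\lesssim\kappa^{-1}\|\dot f\|_\infty$. For large $\kappa$
this forces $\dot f=0$, and then $\dot X=0$ and $\dot v=0$.
\end{proof}

\subsection{The interstitial}\label{sec:intproof}
\begin{proof}[Proof of Theorem \ref{th:int}]
\emph{Step 1: Reduction to a finite core.} Let $\M$ consist of the wells in a
large ball. Multiply the interaction in \eqref{eq:int} by a cut-off in $X$ which
equals one on a much larger ball. The interaction becomes a function
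$\Phi(X,v)$ of finitely many variables, and the dynamics is unchanged until the
jump sequence leaves $\M$.

For each $X$, a bounded number of atoms interact with the interstitial, and
$|w(\ell)|^2\lesssim\kappa^{-1}\<Hw,w\>$. For large $\kappa$ the energy is
therefore uniformly convex in $u$. So the critical points of $U$ correspond to
those of $\V$, with the same index and nullity, and the wells of $U$ project onto
those of $\V$ with convex fibres. On $\overline{\Omega_a}$ we have
$\<Hu_v,u_v\>\lesssim1$, and hence $|v_\ell|<\frac12$ for large $\kappa$. Near
$\overline{\Omega_a}$ the function $\chi$ is thus inactive, and the forces
balance:
\begin{equation}\label{eq:balance}
\nabla_X\Phi=\sum_\ell f_\ell .
\end{equation}
While $q\in\overline{\Omega_a}$, only the atoms of a set $\mathcal C_a$ feel a
force, and $\mathcal C_a$ lies in a translate of a fixed finite set determined by
$R$ and $\chi$. We apply Lemma~\ref{le:rigid} only to these atoms, so that
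$\kappa_0$ does not depend on the size of the ball.

\emph{Step 2: {\rm(REL)}.} By \eqref{eq:balance}, a non-radiating motion in
$\overline{\Omega_a}$ satisfies the hypotheses of Lemma~\ref{le:rigid}. So it is
constant, and Proposition~\ref{pr:rel} applies.

\emph{Step 3: {\rm(DEC)}.} We work in the variables $(X,v)$, since mass weighting
only rescales the entries of $C_a$. Let $M:=\nabla^2\Phi(q_a)$, and denote the
Laplace transforms of $K^+$ and $K_a^+$ by $\tilde K$ and $\tilde K_a$.
Transforming the linearised equations of motion gives, for
$\operatorname{Re}z>0$,
\[
(\mathsf P+\mathsf QM)\tilde K_a=\mathsf Q,\qquad
\mathsf P:=\diag\Big(\frac{m_0z^2}{(1+z)^2}I,\ I\Big),\qquad
\mathsf Q:=\diag\Big(\frac{1}{(1+z)^2}I,\ \tilde K(z)\Big).
\]
The matrix $\mathsf P+\mathsf QM$ is the transform of an invertible matrix times
a Dirac mass, plus a causal kernel in $\A_\gamma$. By the Wiener--Gelfand theorem
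\cite[Ch.~2]{GLS}, its inverse $\mathsf R$ is of the same form, provided that
$\mathsf P+\mathsf QM$ is invertible for all $\operatorname{Re}z\ge0$.

Let $q=(X,v)$ be a null vector and put $f:=-(Mq)_v$. Then
$m_0z^2X+(Mq)_X=0$ and $v=\tilde K(z)f$. If $\operatorname{Re}z>0$, then $q$
extends to a square summable solution of the linearised equations with time
dependence $e^{zt}$. It vanishes because $H_a\ge0$. If $z=0$, then
$\nabla^2U(q_a)q=0$, so again $q=0$. Now let $z=i\omega\ne0$. The number
$\bar q\cdot Mq=m_0\omega^2|X|^2-\bar v\cdot f$ is real, and
\begin{equation}\label{eq:imK}
\tilde K(i\omega)-\tilde K(i\omega)^*=-i\omega\hat C(\omega).
\end{equation}
Hence $\bar f\cdot\hat C(\omega)f=0$, and so $\hat C(\omega)f=0$. By the
linearisation of \eqref{eq:balance}, the real and imaginary parts of
$e^{i\omega t}(X,v,f)$ satisfy the hypotheses of Lemma~\ref{le:rigid}. Thus $X$
and $f$ vanish, and therefore $q=0$.

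It follows that $\tilde K_a=\mathsf{RQ}$ and $K_a\in\A_\gamma$. On the imaginary
axis the first block of $\mathsf Q\mathsf P^*$ is real, so by \eqref{eq:imK}
\[
\tilde K_a-\tilde K_a^*
=\mathsf R(\mathsf Q\mathsf P^*-\mathsf P\mathsf Q^*)\mathsf R^*
=-i\omega\,\mathsf R\diag(0,\hat C)\mathsf R^* .
\]
The left-hand side is the Fourier transform of the odd function $K_a=-C_a'$. The
matrix $\mathsf R\diag(0,\hat C)\mathsf R^*$ is the Fourier transform of a kernel
in $\A_\gamma$, which therefore differs from $C_a$ by a constant. Since $H_a$ is
injective, $C_a$ has time average zero, and the constant vanishes. This proves
(DEC).

\emph{Step 4: Conclusion.} By Laplace's method, conditioning on $X$ lying in a
well of $\V$ differs from conditioning on $q\in\Omega_a$ by $o(1)$ in total
variation. So Theorem~\ref{th:main} applies to $\M$. The rates $\nu_\sigma$ do not
depend on the ball, by \S\,\ref{sec:prelim}. They are periodic, and there are
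finitely many wells modulo $\Lambda$, so the limiting walk does not explode. The
probability that it leaves the ball by a given time tends to zero as the ball
grows. Parts (1) and (2) of Theorem~\ref{th:main} now give the stated
convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:bm}]
Here $\hat h(k)=\sum_i4\sin^2(k_i/2)\,I$. Split $\Chom_\ell$ by a smooth cut-off
in frequency. The low frequency part is a Schwartz function, by
Lemma~\ref{le:low}. The remainder is an oscillatory integral with a smooth
amplitude, whose phase has only the non-degenerate critical points
$\{0,\pi\}^3\setminus\{0\}$. It is $O(|t|^{-3/2})$ by stationary phase. So (HOST)
holds for $\gamma<\frac12$.

For an uncut Gaussian, $\sum_\ell\psi(X-\ell)$ is a product of three theta
functions. By Jacobi's product formula, each factor is a positive function of
$\cos2\pi X_i$ with positive derivative. The critical points are therefore
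$\{0,\frac12\}^3+\Z^3$, and they are non-degenerate. The minima are the cube
centres. The index-1 saddles are the face centres, and each minimises the
function on its face.

For a distant cut-off and large $\kappa$, $\V$ is $C^2$-close to this function,
because the minimising displacement and its $X$-derivative are $O(1/\kappa)$. It
also has the full cubic symmetry. So $\V$ has the same critical points, with the
same properties. Let $E_*$ be its value at the face centres. Then $\{\V<E_*\}$
has exactly one component in each open cube, and (LAND) holds with $R=\sqrt3$.
The six channels out of a well are equivalent by symmetry.

For fixed $T$, Theorem~\ref{th:main}(1) shows that the centre of the current
well, on the time scale $e^{\beta\Delta}$, converges to the simple random walk in
the Skorokhod space over $[0,T]$. By the definition of the $\tau_i$, $X$ stays
within a bounded distance of that centre. Donsker's theorem completes the proof.
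\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Proofs of Lemmas \ref{le:stat} and \ref{le:flux}}\label{sec:stat}
\begin{proof}[Proof of Lemma \ref{le:stat}]
Take increasing finite-dimensional subspaces of $\ell^2$ which contain the range
of $B^*$ and eventually contain each finitely supported displacement. Let $H_N$
be the compression of $H$ to the $N$th subspace. The restricted system is a
finite Hamiltonian system, so its Gibbs measure is invariant. Its core trajectory
is thus stationary, and has the form \eqref{eq:rep} with kernels $C_N$ and $K_N$.

Strong convergence of $H_N$ gives $K_N\to K$ locally uniformly, with all
derivatives. The formula $x\cdot G_Nx=\sup_v(2x\cdot Bv-\<Hv,v\>)$, with $v$ in the
subspace, gives $G_N\to G$. Hence $C_N=G_N-\int_0^tK_N$ converges to $C$ in the
same sense. So $(x,\xi)$ converges in law, with $\xi$ in the topology of locally
uniform convergence. Solutions of \eqref{eq:volt} depend continuously on the
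kernel and the forcing. The core trajectories therefore converge in law to $q$,
which is consequently stationary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:flux}]
This is Rice's formula. Put $y:=y_\sigma(q)$ and $e:=e_\sigma$, and let
$\vartheta\in C_c(\R)$. Let $g$ be bounded and continuous on $C^2_{\rm loc}(\R)$,
and suppose that it vanishes unless $\dot y(0)\ge\varepsilon$ and
$|\ddot y|\le1/\varepsilon$ on $[-1,1]$. Then
$S(\lambda):=\sum_{t:\,y(t)=\lambda}\vartheta(t)g(q(t+\cdot))$ is bounded and
continuous in $\lambda$, since the contributing times are transversal and
uniformly separated. For a test function $\eta$, a change of variables gives
\[
\int\eta(\lambda)S(\lambda)\,d\lambda
=\int\vartheta(t)\,\eta(y(t))\,\dot y(t)_+\,g(q(t+\cdot))\,dt .
\]
We take expectations and use stationarity and \eqref{eq:rep}. For almost every
$\lambda$,
\[
\Ex S(\lambda)=\frac{\int\vartheta}{Z_\beta|e|}\int_{y_\sigma=\lambda}
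\Ex\big[(e\cdot\dot\xi(0))_+\,g(Q[x,\xi])\big]e^{-\beta U(x)}\,dS(x).
\]
Both sides are continuous in $\lambda$, so the identity holds at $\lambda=0$. A
monotone class argument extends it to all measurable $g\geq0$ supported in
$\{\dot y(0)>0\}$. The variance of $e\cdot\dot\xi(0)$ is
$|\phi_\sigma|^2/\beta=1/\beta$, so \eqref{eq:rice} holds with
\[
J_\sigma=\frac{1}{\sqrt{2\pi\beta}\,Z_\beta|e|}\int_{\Gamma_\sigma}e^{-\beta U}\,dS .
\]
Write $U'':=\nabla^2U(q_\sigma)$. By \eqref{eq:eb},
\[
|e|^2\det\big(U''|_{e^\perp}\big)=\det U''\;e\cdot(U'')^{-1}e
=|\det U''|/\omega_\sigma^2 .
\]
Laplace's method, applied to $J_\sigma$ and to $\pi_a$, now gives
$J_\sigma/\pi_a=(1+o(1))\K_\sigma$. It also shows that each $J_\sigma$ is
comparable to $Z_\beta^{-1}\beta^{-n/2}e^{-\beta E_*}$, which is at least
$e^{-c\beta}$.

Finally, let $\eta\ge0$ be smooth, compactly supported in
$\{U>E_*+\varepsilon_0/2\}$, and equal to one on
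$\partial D_a\cap\{U=E_*+\varepsilon_0\}$. By stationarity,
\[
\Ex\sup_{[0,1]}\eta(q)\le\Ex\,\eta(x)+\Ex|\nabla\eta(x)|\,\Ex|\dot\xi(0)|
\lesssim Z_\beta^{-1}e^{-\beta(E_*+\varepsilon_0/2)}=o(J).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{le:low}}\label{sec:low}
Write $k=se$ with $e\in S^2$. Then $\hat h(se)=s^2\alpha(s,e)$, where $\alpha$ is
even and analytic in $s$, and $\alpha(0,e)$ is uniformly positive definite. Put
$\Xi(s):=s\alpha^{1/2}$ and $w(s):=\alpha^{-1}\cos(se\cdot\ell)$. Fix a small
$s_0>0$. For a test function $\eta$ supported sufficiently close to zero, polar
coordinates give
\[
\frac1{2\pi}\int\eta(\omega)\,\widehat{\Chom_\ell}(\omega)\,d\omega
=\frac1{2|\B|}\int_{S^2}\int_{-s_0}^{s_0}\eta(\Xi(s))\,w(s)\,ds\,de .
\]
(Both sides vanish for odd $\eta$.) For complex $|s|\le s_0$ we have
$\Xi'(s)=\alpha(0,e)^{1/2}+O(s_0^2)$. So the matrix $\operatorname{Im}\Xi(s)$ is
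definite for non-real $s$, with the sign of $\operatorname{Im}s$. We express
$\eta(\Xi)$ by Stone's formula, through the resolvents
$(\Xi-\omega\mp i\varepsilon)^{-1}$. In these two terms the path $[-s_0,s_0]$ can
be moved to the lower and to the upper half circle, respectively. Letting
$\varepsilon\to0$, we obtain for small $|\omega|$
\[
\widehat{\Chom_\ell}(\omega)=\frac\pi{|\B|}\int_{S^2}\frac1{2\pi i}
\oint_{|s|=s_0}(\Xi(s)-\omega)^{-1}w(s)\,ds\,de .
\]
Since $\Xi$ is uniformly invertible on the circle, this is analytic near
$\omega=0$. It is even because $\Chom_\ell$ is even. At $\omega=0$ the residue
theorem gives $A_0=\pi|\B|^{-1}\int_{S^2}\alpha(0,e)^{-3/2}\,de$. \qed

\subsection{Proof of Proposition \ref{pr:bdo}}\label{sec:bdo}
Take $H=\Hhom$, and let $B$ be a basis of the finite differences in the defect
core. The supercell energy is $\E_N(u)=\frac12\<\Hhom_Nu,u\>+\Phi(Bu)$. Inverting
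on displacements of mean zero, put $G_N:=B(\Hhom_N)^{-1}B^*$. This is a Riemann
sum for $G$ with a bounded integrand, so $G_N\to G$. By Sylvester's identity, on
displacements of mean zero,
\[
\frac{\det\nabla^2\E_N(u)}{\det\Hhom_N}=\det\big(I+G_N\nabla^2\Phi(Bu)\big).
\]
By \cite[\S\S\,2.3 and 2.6]{BDO}, the core variables and energies of the
supercell minimum and saddle converge to those of $q_a$ and $q_\sigma$, and the
negative eigenvalue converges to $-\omega_\sigma^2$. That eigenvalue is omitted
from the product in \eqref{eq:vin}. Hence
\[
\frac{\prod\lambda_j^{\rm min}}{\prod\lambda_j^{\rm saddle}}\longrightarrow
\omega_\sigma^2\,\frac{\det(I+G\nabla^2\Phi(q_a))}
{|\det(I+G\nabla^2\Phi(q_\sigma))|}=(2\pi\nu_\sigma)^2 .\qed
\]

\begin{thebibliography}{BEGK04}

\bibitem[AVE07]{AVE} G.~Ariel and E.~Vanden-Eijnden. Testing transition state
theory on Kac--Zwanzig model. \emph{J. Stat. Phys.}, 126:43--73, 2007.

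\bibitem[AW09]{AW} J.-M.~Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of
Random Processes and Fields}. Wiley, 2009.

\bibitem[BBM10]{BBM} F.~Barret, A.~Bovier, and S.~M\'el\'eard. Uniform estimates
for metastable transition times in a coupled bistable system. \emph{Electron. J.
Probab.}, 15:323--345, 2010.

\bibitem[BDG26]{BDG} M.~Brooks and G.~Di~Ges\`u. Eyring--Kramers asymptotics for
infinite-dimensional stochastic gradient systems. arXiv:2606.16083, 2026.

\bibitem[BDO18]{BDO} J.~Braun, M.~H.~Duong, and C.~Ortner. Thermodynamic limit of
the transition rate of a crystalline defect. arXiv:1810.11643, 2018.

\bibitem[BEGK04]{BEGK} A.~Bovier, M.~Eckhoff, V.~Gayrard, and M.~Klein.
Metastability in reversible diffusion processes I. \emph{J. Eur. Math. Soc.},
6:399--424, 2004.

\bibitem[BGS16]{BGS} T.~Bodineau, I.~Gallagher, and L.~Saint-Raymond. The
Brownian motion as the limit of a deterministic system of hard-spheres.
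\emph{Invent. Math.}, 203:493--553, 2016.

\bibitem[Cha78]{Cha} D.~Chandler. Statistical mechanics of isomerization dynamics
in liquids and the transition state approximation. \emph{J. Chem. Phys.},
68:2959--2970, 1978.

\bibitem[DK13]{DK} W.~De~Roeck and A.~Kupiainen. Diffusion for a quantum particle
coupled to phonons in $d\ge3$. \emph{Comm. Math. Phys.}, 323:889--973, 2013.

\bibitem[EOS16]{EOS} V.~Ehrlacher, C.~Ortner, and A.~V.~Shapeev. Analysis of
boundary conditions for crystal defect atomistic simulations. \emph{Arch. Ration.
Mech. Anal.}, 222:1217--1268, 2016.

\bibitem[FKM65]{FKM} G.~W.~Ford, M.~Kac, and P.~Mazur. Statistical mechanics of
assemblies of coupled oscillators. \emph{J. Math. Phys.}, 6:504--515, 1965.

\bibitem[GLS90]{GLS} G.~Gripenberg, S.-O.~Londen, and O.~Staffans. \emph{Volterra
Integral and Functional Equations}. Cambridge University Press, 1990.

\bibitem[JP98]{JP} V.~Jak\v si\'c and C.-A.~Pillet. Ergodic properties of
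classical dissipative systems I. \emph{Acta Math.}, 181:245--282, 1998.

\bibitem[KSK97]{KSK} A.~Komech, H.~Spohn, and M.~Kunze. Long-time asymptotics for
a classical particle interacting with a scalar wave field. \emph{Comm. Partial
Differential Equations}, 22:307--335, 1997.

\bibitem[LLN22]{LLN} T.~Leli\`evre, D.~Le~Peutrec, and B.~Nectoux.
Eyring--Kramers exit rates for the overdamped Langevin dynamics: the case with
saddle points on the boundary. arXiv:2207.09284, 2022.

\bibitem[LRS25]{LRS} S.~Lee, M.~Ramil, and I.~Seo. Eyring--Kramers law for the
underdamped Langevin process. arXiv:2503.12610, 2025.

\bibitem[MV20]{MV} S.~Muirhead and H.~Vanneuville. The sharp phase transition for
level set percolation of smooth planar Gaussian fields. \emph{Ann. Inst. Henri
Poincar\'e Probab. Stat.}, 56:1358--1390, 2020.

\bibitem[PGH89]{PGH} E.~Pollak, H.~Grabert, and P.~H\"anggi. Theory of activated
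rate processes for arbitrary frequency dependent friction: solution of the
turnover problem. \emph{J. Chem. Phys.}, 91:4073--4087, 1989.

\bibitem[Pol86]{Pol} E.~Pollak. Theory of activated rate processes: a new
derivation of Kramers' expression. \emph{J. Chem. Phys.}, 85:865--867, 1986.

\bibitem[Vin57]{Vin} G.~H.~Vineyard. Frequency factors and isotope effects in
solid state rate processes. \emph{J. Phys. Chem. Solids}, 3:121--127, 1957.

\bibitem[Vot07]{Vot} A.~F.~Voter. Introduction to the kinetic Monte Carlo method.
In \emph{Radiation Effects in Solids}, pages 1--23. Springer, 2007.

\bibitem[Zwa73]{Zwa} R.~Zwanzig. Nonlinear generalized Langevin equations.
\emph{J. Stat. Phys.}, 9:215--220, 1973.

\end{thebibliography}
\end{document}
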